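# Symplectic fillability of Seifert fibred spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which contact structures on a closed Seifert fibred space with orientable base are weakly fillable, and which are strongly fillable, for every genus and every number of singular fibres. A zero-twisting structure is described by a multicurve on the base and the signs of a Legendrian surgery. We show that it is strongly fillable if and only if it is Stein fillable. This happens exactly when the multicurve cuts the base into two pieces of equal genus and the singular fibres form enough balanced pairs. Over the sphere weak fillability gives nothing more, while in positive genus it is decided by the multicurve alone. In particular, every fillable structure on a Brieskorn sphere is negative-twisting, and so appears in the classification of Cavallo and Matkovič.

## 1. Introduction

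In [Gi2] and [H2] Giroux and Honda classified tight contact structures on circle bundles by means of the maximal twisting number of a Legendrian fibre. The same invariant divides the contact structures on any Seifert fibred space into two families. A structure is *zero-twisting* if, after an isotopy, some regular fibre is Legendrian and its contact framing equals the fibration framing. Otherwise it is *negative-twisting*.

The negative-twisting structures are now well understood. Massot [Ms] classified them when the base has positive genus. Cavallo and Matkovič [CM1, CM2] did so over the sphere, and proved that there they are all fillable. Together with earlier work of Matkovič [Mt], this gives all the fillable structures on small Seifert fibred spaces [CM2, Theorem 1.10].

With four or more singular fibres, or in positive genus, the zero-twisting structures are infinite in number, and their fillability was known only in special cases. For circle bundles, Lisi, Van Horn-Morris and Wendl [LVW] settled strong fillability. Weak fillability was not settled even there: Niederkrüger and Wendl [NW] constructed weak fillings in some cases, and obstructions were found in [LS1, GH, NW]. Over the sphere, Cavallo and Matkovič [CM3] recently found Stein fillable examples containing half Giroux torsion. In this paper we solve both the weak and the strong problem in general.

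We write $M=M(g;e_0;r_1,\dots,r_n)$, with $n\ge0$ and $r_j\in(0,1)\cap\mathbb Q$, for the result of $(-1/r_j)$-surgery on $n$ fibres of the circle bundle with Euler number $e_0$ over a closed oriented surface $B$ of genus $g$. We set $e(M)=e_0+\sum r_j$. Contact structures are positive and cooriented.

### Zero-twisting structures

Let $\Gamma\subset B$ be a non-empty multicurve that splits $B$ into subsurfaces $B_+$ and $B_-$, each with boundary $\Gamma$. We call the components of $B\setminus\Gamma$ *regions*. The circle bundle carries an $S^1$-invariant contact structure $\xi_\Gamma$ whose Legendrian fibres are those over $\Gamma$. Choose points $x_1,\dots,x_n\in\Gamma$ and perform contact $(-1/r_j)$-surgery on the fibre over $x_j$.

If $-1/r=[m_1,\dots,m_\ell]$ with $m_l\le-2$, such a surgery is Legendrian surgery on knots $K_1,\dots,K_\ell$ [DGS]. Here $K_1$ is the fibre stabilised $|m_1|-1$ times, and $K_l$ is a push-off of $K_{l-1}$ stabilised $|m_l|-2$ more times.

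A *diagram* $D$ consists of $\Gamma$, the points $x_j$ and the signs of all these stabilisations. It defines a contact structure $\xi_D$ on $M$. Every zero-twisting tight structure is of this form, see Proposition 2.2.

Define the truncations of $r$ by $r^{(0)}=0$ and $-1/r^{(l)}=[m_1,\dots,m_l]$. We put $r^+=r^{(l)}$, where $l$ is maximal such that $K_1,\dots,K_l$ have no negative stabilisation, and we define $r^-$ symmetrically. A pair of indices $(i,j)$ is *balanced* when
$$r_i^++r_j^-\ge1 .$$
Pairs are *disjoint* if no index occurs twice. A *vertical torus* is the preimage of a simple closed curve in $B$ that avoids the singular points.

**Theorem 1.1** *For every diagram $D$ the following are equivalent.*

1. *$\xi_D$ is Stein fillable.*
2. *$\xi_D$ is strongly fillable.*
3. *$\xi_D$ has a weak filling in which all vertical tori have zero symplectic area.*
4. *$B_+$ and $B_-$ are connected and have the same genus, and there are at least $-e_0$ disjoint balanced pairs.*

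The condition on pairs is empty when $e_0\ge0$. The case $n=0$ is due to [LVW], and the case $g=0$, $n=3$, $e_0=-1$ to [Mt]. Over the sphere, fillings for diagrams of the kind in (4) are constructed in [Mt, CM3].

**Theorem 1.2** *If $g=0$, then $\xi_D$ is weakly fillable if and only if it is Stein fillable. If $g\ge1$, then $\xi_D$ is weakly fillable if and only if every region contains a simple closed curve which is non-separating in $B$.*

In positive genus, then, weak fillability depends neither on the Seifert coefficients nor on the signs.

### Negative-twisting structures

The other family is covered by the following statement. For $g=0$ it is due to Cavallo and Matkovič, and for $g\ge1$ we deduce it from the normal forms of Massot.

**Theorem 1.3** *Every negative-twisting structure is weakly fillable. It is strongly fillable unless $M$ is a torus bundle over the circle and the structure has Giroux torsion.*

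Theorems 1.1, 1.2 and 1.3 together decide weak and strong fillability for every contact structure on $M$. We do not treat non-orientable bases, the question of when two diagrams give isotopic structures, or Stein fillability in the negative-twisting case.

### Applications

**Corollary 1.4** *The manifold $M$ carries a strongly fillable zero-twisting structure if and only if there are at least $-e_0$ disjoint pairs $(i,j)$, with $i\ne j$, such that $r_i+r_j\ge1$. If $g=0$ and there are no such pairs, then every weakly fillable structure on $M$ is negative-twisting.*

Over the sphere, this gives a converse to the existence theorem of [CM3].

**Corollary 1.5** *Every weakly fillable structure on a Brieskorn sphere $\Sigma(a_1,\dots,a_n)$ with $n\ge3$, with either orientation, is negative-twisting. Hence [CM1, CM2] classify all of them up to isotopy.*

### Sample computations

Take $M(0;-2;\frac35,\frac25,\frac12,\frac12)$. No diagram with disconnected $\Gamma$ is fillable. For a fixed connected $\Gamma$ there are $4\cdot3\cdot2\cdot2=48$ choices of rotation numbers. Exactly four are fillable: each leg must have stabilisations of one sign only, with opposite signs on the first two legs and on the last two.

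Now take $g=4$, connected $\Gamma$ and arbitrary Seifert coefficients. If the two regions have genera $0$ and $4$, then $\xi_D$ is not weakly fillable. If they have genera $1$ and $3$, it is weakly but not strongly fillable. If both have genus $2$, it is weakly fillable, and it is Stein fillable exactly when there are $-e_0$ disjoint balanced pairs.

### The method

We attach symplectic handles along the singular fibres of a filling, and then close it up by symplectic cuts. The result contains a symplectic sphere of square zero, so McDuff's theorem applies, as in Lisca's work on lens spaces [Li].

For a virtually overtwisted structure the cap contains spheres which are not symplectic. Their Chern numbers record where the signs change, and this is what makes the obstruction sharp. The final counting argument is a homological form of the count of Dehn twists in [PV, Mt]. It needs no planar open book, and so works in any genus.

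The handles are those of Gay [Ga1], Wendl [We] and Niederkrüger and Wendl [NW]. Complementary legs were used in a related way by Lecuona and Lisca [LL].

## 2. Diagrams and solid tori

### 2.1 Invariant structures

Let $\alpha$ be an $S^1$-invariant contact form on a Seifert fibred space, and let $\partial_\theta$ generate the action. The function $f=\alpha(\partial_\theta)$ descends to the base. Its zero set is a multicurve $\Gamma$, and $B_\pm=\{\pm f\ge0\}$.

By Lutz [Lu], every non-empty splitting multicurve that avoids the singular points arises in this way. Moreover, it determines the structure up to equivariant isotopy. The proof uses only that the contact condition is convex once $f$ is fixed, so it allows singular fibres. Invariant structures with $\Gamma=\emptyset$ exist when $e(M)<0$.

We may take $\alpha=s\,d\theta+d\varphi$ near each component $\{s=0\}$ of $\Gamma$. We may also take $\alpha$ to be $T^2$-invariant near any given disjoint vertical tori inside the regions.

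A fibre over $\Gamma$ is Legendrian with twisting number zero. Its two transverse push-offs are the nearby fibres over $B_+$ and $B_-$. Legendrian surgery on it gives $\xi_\Gamma$ on the bundle whose Euler number is larger by one.

### 2.2 The surgery solid tori

Let $V$ be the solid torus glued in at one of the points $x_j$. We measure slopes so that its meridian is $r=r_j$ and the fibre is $\infty$. We identify a slope with the vector (numerator, denominator). Let
$$u_0=(1,0),\quad u_1=(1,1),\quad u_2,\ \dots,\ u_k=r$$
be the shortest decreasing Farey path from $\infty$ to $r$. Then
$$u_{t+1}+u_{t-1}=d_tu_t,\qquad d_t\ge2,\qquad 1\le t\le k-1 .$$

We use the following standard description [Gi1, H1, DGS].

- A tight structure on $V$ with two vertical dividing curves is a union of basic slices $[u_t,u_{t-1}]$ with signs $\epsilon_t$, for $1\le t\le k-1$, and of a standard neighbourhood of a Legendrian core.
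- The slices with $u_t-u_{t-1}=r^{(l-1)}$ form the $l$-th continued fraction block. Their signs are those of the new stabilisations of $K_l$. Every tight structure on $V$ arises from such a surgery.
- A solid torus whose slices all have the same sign $\epsilon$ is $T^2$-invariant, up to a perturbation of its boundary. Its core is transverse, with sign $\epsilon$ relative to the orientation of the fibres.

In particular, if all the stabilisations at $x_j$ have sign $\epsilon$, then the structure is $S^1$-invariant there, with the singular point in $B_\epsilon$.

We call $\epsilon_1$ the *sign* of the singular fibre. We denote by $p$ the largest index such that $\epsilon_1=\dots=\epsilon_p$, and we say that the fibre is *mixed* if $p<k-1$.

**Lemma 2.1** *Let $G$ be the $p\times p$ tridiagonal matrix whose off-diagonal entries are $-1$. Its diagonal is $d_1,\dots,d_p$ if the fibre is not mixed, and $d_1,\dots,d_{p-1},d_p-1$ if it is. Then $G$ is positive-definite, and $(G^{-1})_{11}=1-r^{\epsilon_1}$.*

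*Proof.* Run the recursion for $p$ steps using the diagonal of $G$. It ends at $u_k=r$ in the first case, and at $u_{p+1}-u_p$ in the second. The slice $[u_{p+1},u_p]$ is the outermost one of the opposite sign. So in both cases the final vector is $r^{\epsilon_1}=(b,a)$.

The denominators satisfy the recursion with initial values $0,1$. The differences between denominator and numerator satisfy it with initial values $-1,0$. Hence $a=\det G$, and $a-b$ is the minor obtained by deleting the first row and column. The leading minors of $G$ are denominators, so they are positive. ∎

### 2.3 The normal form

The next fact is well known, compare [LS2].

**Proposition 2.2** *Every zero-twisting tight structure on $M$ is isotopic to some $\xi_D$.*

*Proof.* Make the singular fibres Legendrian. Join the boundaries of their standard neighbourhoods to parallel copies of a zero-twisting regular fibre by convex vertical annuli. By the imbalance principle [H1], the neighbourhoods thicken to solid tori with two vertical dividing curves. If $n=0$, we use a standard neighbourhood of the regular fibre instead.

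The complement is a trivial circle bundle with vertical dividing curves on its boundary. So the structure on it is isotopic to an $S^1$-invariant one [Gi2, H2]. Filling it with standard neighbourhoods of Legendrian fibres gives some $\xi_\Gamma$, and the solid tori are described by Subsection 2.2. ∎

## 3. Modifying a filling

We use freely that Legendrian surgery preserves Stein and weak fillability [EH, DG], and that any boundary component of a weak filling can be capped off [El]. We also need the following result of Eliashberg [El], in the form given in [NW].

**Lemma 3.1** *Let $(W,\omega)$ be a weak filling of $(M,\ker\alpha)$, and let $\Omega$ be a closed $2$-form on $M$ cohomologous to $\omega|_M$. Then $\omega$ extends over $[0,\infty)\times M$, with every level weakly convex, so that $\omega=d(e^\tau\alpha)+\Omega$ for large $\tau$.*

In particular, if $\omega|_M$ is exact then $M$ is strongly fillable.

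### 3.1 Toric handles

A *toric domain* is a solid or thickened torus on which $\alpha$ is $T^2$-invariant. We regard a primitive class $v\in H_1(T^2)$ as the generator of a circle action. The function $\alpha(v)$ vanishes, transversely, on the tori whose characteristic foliation has slope $v$.

The next two lemmas are forms of constructions in [Ga1, We] and [NW] respectively. We include proofs because we need the explicit models.

**Lemma 3.2** *Let $(W,\omega)$ be a weak filling of $(M,\xi)$, and let $U$ be a toric domain on which $\omega$ is exact. Suppose that $\alpha(v)<0$ along $\partial U$, and that $U_v=\{\alpha(v)\ge0\}$ is either*

*(a) a solid torus around the core of $U$, with $v$ a longitude, or*

*(b) a thickened torus.*

*Let $(M',\xi')$ be the contact cut obtained by deleting the interior of $U_v$ and collapsing the $v$-circles on its boundary. Then $W$ extends to a weak filling of $(M',\xi')$.*

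*In case (a) we attach a $2$-handle with framing $v$. Its core and co-core are symplectic discs meeting positively. They end on the transverse cores of the old and of the new solid torus, respectively.*

*Proof.* Apply Lemma 3.1 with $\Omega=0$ on $U$. Over $U$ the function $\Phi=e^\tau\alpha(v)$ generates the circle action of $v$. For large $c$ this action is free on the regular level $\{\Phi=c\}$, which lies over the interior of $U_v$. Delete $\{\Phi>c\}$ and take the symplectic cut [Le].

For large $T$ the level $\{\tau=T\}$ of the result is obtained from $M$ by collapsing along $\{\alpha(v)=\delta\}$, where $\delta=ce^{-T}$. Let $\eta$ be a constant $1$-form on $T^2$ with $\eta(v)=1$. Let $\chi$ be an invariant cut-off function in $U$, equal to one near $\partial U_v$.

The form $\alpha-\delta\chi\eta$ descends to this level. As $T\to\infty$ it converges to the form of the contact cut, and $e^{-T}\omega$ converges to $d\alpha$. So for large $T$ it defines a contact structure, isomorphic to $\xi'$ by Gray stability, which is dominated by $\omega$.

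In case (a), the core of the handle is the image of the cylinder over the core of $U$, and the co-core is $\{\Phi=c\}/S^1$. These are the two toric divisors through the new fixed point. ∎

**Lemma 3.3** *Let $(W,\omega)$ be a weak filling of $(M,\xi)$, possibly disconnected.*

*(a) Let $T$ be a torus of non-zero area with a toric neighbourhood. Replace $\xi$ on this neighbourhood by any toric structure which agrees with $\xi$ near the boundary. The result is weakly filled by an extension of $W$.*

*(b) Let $T_1,T_2$ be oriented tori of the same non-zero area, with disjoint toric neighbourhoods. Cut along both and reglue crosswise, using any orientation-preserving linear identification $T_1\cong T_2$ and inserting any toric layers that match the two sides. The result is weakly fillable.*

*Proof.* By Lemma 3.1 we may assume, after rescaling $\alpha$, that on $T\times I$
$$\omega|_M=d\alpha+\kappa\,d\varphi\wedge d\theta,\qquad \alpha=a(s)\,d\varphi+b(s)\,d\theta,\qquad\kappa\ne0 .$$
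Replace $\varphi$ by $\varphi+b/\kappa$ and $\theta$ by $\theta-a/\kappa$. In the new coordinates
$$\omega|_M=\kappa\,d\varphi\wedge d\theta,\qquad \alpha=a(s)\,d\varphi+b(s)\,d\theta+h(s)\,ds .$$

For forms of this shape, the contact condition involves only the curve $(a,b)$. The function $h$ does not affect the isomorphism class. Domination by $\omega$ is the condition $\kappa h>0$, when $ds\wedge d\varphi\wedge d\theta$ is the orientation of $M$. So we may change the curve $(a,b)$ freely among contact ones, which proves (a).

For (b), a neighbourhood of $T_i\times I$ in $W$ is the symplectic product of $T_i$ with a half-disc. Join the two half-discs by an oriented $1$-handle and take the product with the torus. On the two new pieces of boundary $\omega$ is again $\kappa\,d\varphi\wedge d\theta$. We extend the contact form over them with the required curves $(a,b)$ and with $\kappa h>0$. ∎

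### 3.2 The cap

**Proposition 3.4** *Let $(W,\omega)$ be a weak filling of $\xi_D$. Then $W$ extends to a weak filling $W_1$ of $\xi_\Gamma$ on the circle bundle $M_1$ with Euler number $e_0+n$, in which the vertical tori have the same areas.*

*If these areas all vanish, then $W_1$ embeds in a closed symplectic manifold $X$ containing the following surfaces.*

1. *For each region $R$, a symplectic surface $C_R$ with the genus of $R$. These are pairwise disjoint, and $\sum C_R^2=-e_0-n$.*
2. *For each component $\gamma$ of $\Gamma$, a symplectic sphere $S_\gamma$ of square zero. These are pairwise disjoint, and $S_\gamma$ meets $C_R$ once, positively, if $\gamma\subset\partial R$, and is disjoint from it otherwise.*
3. *For each singular fibre, smooth spheres $A_1,\dots,A_p$, and a further sphere $A_{p+1}$ if the fibre is mixed. They satisfy $A_t^2=-d_t$ and $A_t\cdot A_{t+1}=1$. Moreover $A_1\cdot C_R=1$ for the region $R$ of sign $\epsilon_1$ adjacent to $x_j$. All other intersection numbers involving these spheres vanish.*

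*The Chern numbers of the last spheres are*
$$c_1(A_t)=2-d_t\quad(t\le p),\qquad c_1(A_{p+1})=d_{p+1}.\tag{3.1}$$

*Proof.* **The handles.** We work in each solid torus $V$ from the inside out. Suppose that the current meridian is $u_{t+1}$, starting from $t=k-1$.

The part of $V$ bounded by the torus of slope $u_{t-1}$ has a single signed slice. So it is toric, with a transverse core of sign $\epsilon_t$, and it contains a linearly foliated torus of the longitudinal slope $u_t$. Lemma 3.2(a), with $v=\pm u_t$, attaches a handle $\mathfrak h_t$ that changes the meridian to $u_t$. The slices outside are untouched.

After $\mathfrak h_1$ the meridian has slope $1$, and the solid torus is a standard neighbourhood of a Legendrian fibre. Doing this for every $j$ gives $(M_1,\xi_\Gamma)$. The co-core of $\mathfrak h_1$ ends on a fibre over the adjacent region of sign $\epsilon_1$. Vertical tori can be moved off the solid tori, so their areas do not change.

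**The closed manifold.** If these areas vanish, the Gysin sequence shows that $[\omega|_{M_1}]$ is pulled back from $B$. We apply Lemma 3.1 with an invariant form $\alpha$ as in Subsection 2.1. For $\Omega$ we take the pull-back of a $2$-form supported in a small disc, away from $\Gamma$ and from the fibres just mentioned.

On the end, the circle action has moment map $e^\tau f$. We cut at $e^\tau f=\pm c$ for a large $c$, keeping the part in between.

For large $\tau$, what remains lies over small collars of $\Gamma$. There $\alpha=s\,d\theta+d\varphi$, and the torus action has moment map $(e^\tau s,e^\tau)$, with image a half-strip. We cut each half-strip at a large value of $e^\tau$, using the action of $\partial_\varphi$. This closes it up by a copy of $S^2\times D^2$ and gives $X$.

The first cuts produce the surfaces $C_R$, and the second ones the spheres $S_\gamma$. Over $R$, the normal circle bundle of $C_R$ is $M_1|_R$ with reversed orientation, trivialised along the boundary by $\partial_\varphi$. These trivialisations agree on the two sides of each $\gamma$. So the numbers $C_R^2$ add up to $-e(M_1)=-e_0-n$.

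The cylinder over a fibre above $R$ closes up to a symplectic disc which meets $C_R$ once.

**The spheres.** The sphere $A_t$ is made of two discs. The lower one, $\Delta$, is the co-core of $\mathfrak h_t$. The upper one, $\Delta'$, is the core of $\mathfrak h_{t-1}$, or the fibre disc just described when $t=1$. Set $\epsilon_0=\epsilon_1$.

Both discs end in the solid torus with meridian $u_t$ and boundary slope $u_{t-1}$. This is a standard neighbourhood of a Legendrian knot $\Lambda$ with contact framing $u_{t-1}$. The discs end on transverse push-offs of $\Lambda$, with signs $\epsilon_t$ and $\epsilon_{t-1}$, which we join by an annulus.

We orient $A_t$ so that $\Delta'$ has its symplectic orientation. Then $\Delta$ has its symplectic orientation for $t\le p$, and the opposite one for $t=p+1$. This gives the stated intersections between different surfaces.

Trivialise $\xi$ on the solid torus by extending $T\Lambda$. Together with $\partial_\tau$, this trivialises the complex bundle $TX$ there. Along either push-off it induces the framing $u_{t-1}$.

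The discs $\Delta'$ and $\Delta$ induce the framings $u_{t-1}$ and $u_{t+1}$. So, relative to our trivialisation, $\Delta'\cdot\Delta'=0$ and $\Delta\cdot\Delta=-d_t$, as in any toric chain. Hence $A_t^2=-d_t$.

With their symplectic orientations, the adjunction formula gives $c_1(\Delta')=1$ and $c_1(\Delta)=1-d_t$. Adding these numbers for $t\le p$, and subtracting them for $t=p+1$, proves (3.1). ∎

## 4. Strong fillability

In Theorem 1.1 the implications (1)⇒(2)⇒(3) are immediate. We prove (4)⇒(1) and then (3)⇒(4).

### 4.1 The Stein fillings

Assume (4). Let $m=\max(0,-e_0)$ and choose $m$ disjoint balanced pairs.

For such a pair $(i,j)$, let $s$ be the fraction with least denominator in $[1-r_j^-,\,r_i^+]$. The larger Farey parent of $s$ has a smaller denominator, so it exceeds $r_i^+$. The numbers from $s$ up to, but excluding, this parent are exactly those whose continued fraction begins with that of $s$. Thus $s$ is a truncation of $r_i^+$. Likewise $1-s$ is a truncation of $r_j^-$; compare [LL, Lemma 3.2].

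Perform only the surgeries corresponding to these truncations, on the bundle with Euler number $-m$. We obtain an invariant structure $\xi_0$ on
$$M_0=M(g;-m;s_1,1-s_1,\dots,s_m,1-s_m).$$
Its multicurve is $\Gamma$, with the points $s_t$ in $B_+$ and the points $1-s_t$ in $B_-$. We recover $\xi_D$ by Legendrian surgery on the remaining knots and on $e_0+m$ further fibres over $\Gamma$. So it suffices to find a Stein filling of $\xi_0$.

Let $N$ be the part of $M_0$ over $B_+$. Since $\partial B_+\ne\emptyset$, we can write $N=(\Sigma\times S^1)/\mathbb Z_a$. Here $\Sigma$ is a compact Riemann surface with boundary, and $\mathbb Z_a$ acts holomorphically on $\Sigma$, by rotations on $S^1$, and freely on the product.

Choose an invariant strictly subharmonic function $\phi\le1$ on $\Sigma$ with $\partial\Sigma=\{\phi=1\}$ a regular level. Then
$$W_0=\{(z,w)\in\Sigma\times\mathbb C^*\mid\phi(z)+(\log|w|)^2\le1\}/\mathbb Z_a$$
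is a Stein domain diffeomorphic to $N\times[-1,1]$.

Its boundary is the double of $N$. Because $B_+$ and $B_-$ are connected and of equal genus, this double is $M_0$. The induced contact form is invariant under rotation of $w$, and $\alpha(\partial_\theta)$ is a non-zero constant multiple of $\log|w|$. So its two regions are the two copies of $B_+$. By Subsection 2.1 the boundary is contactomorphic to $(M_0,\xi_0)$, up to the choice of coorientation. This proves (1). ∎

### 4.2 The ruled surface

Assume (3), and let $X$ be as in Proposition 3.4. We use McDuff's theorem [Mc]: a closed connected symplectic $4$-manifold containing an embedded symplectic sphere of square zero is a blow-up of a symplectic $S^2$-bundle, with this sphere as a fibre.

Fix $\gamma$, put $F=[S_\gamma]$, and let $h$ be the genus of the base of the ruling. Then $H_2(X)$ has a basis $\sigma,F,E_1,\dots,E_\nu$, where $\sigma$ is a section of the bundle and the $E_i$ are the exceptional classes.

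Any other sphere $S_{\gamma'}$ has square zero and positive area, and is orthogonal to $F$. So its class is a positive multiple of $F$, and it meets the same surfaces $C_R$ as $S_\gamma$. Therefore there are only two regions. We denote the two surfaces by $C_+$ and $C_-$.

A class $H$ with $H\cdot F=1$ has the form $\sigma+aF-\sum y_iE_i$. We write $y(H)=(y_1,\dots,y_\nu)$. Direct computation gives
$$c_1(H)-H^2=2-2h+\sum y_i(y_i-1),\tag{4.1}$$
$$(H-H')\cdot(H''-H''')=-\langle y(H)-y(H'),\,y(H'')-y(H''')\rangle .\tag{4.2}$$

By adjunction and (4.1), the genus of $C_\pm$ is at most $h$. It is also at least $h$, because $C_\pm$ maps to the base with degree one. Hence $B_+$ and $B_-$ both have genus $h$, which is the first half of (4).

### 4.3 The balanced pairs

Call $H$ a *section class* if $H\cdot F=1$ and $c_1(H)-H^2=2-2h$. By (4.1) we then have $y(H)\in\{0,1\}^\nu$. Both $C_+$ and $C_-$ are section classes.

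From now on we use only differences of the vectors $y(H)$. So we may reflect some coordinates of the cube and assume that $y(C_+)=0$. Let $Y\subset\{1,\dots,\nu\}$ be the support of $y(C_-)$. By (4.2),
$$|Y|=-(C_+-C_-)^2=e_0+n .\tag{4.3}$$

Consider a singular fibre of sign $\epsilon$. By (3.1) and the intersection numbers in Proposition 3.4, the classes
$$H_t=C_\epsilon+A_1+\dots+A_t\quad(1\le t\le p),\qquad H_*=C_\epsilon-A_{p+1}$$
are section classes. The last one is defined only when the fibre is mixed.

For a positive fibre, let $I_t$ and $I_*$ be the supports of $y(H_t)$ and $y(H_*)$. Equation (4.2) gives
$$|I_t\cap Y|=1,\qquad|I_1\setminus I_t|\le1,\qquad I_*\cap Y=\emptyset,\qquad|I_*\cap I_t|=\begin{cases}1&t=p\\0&t<p.\end{cases}\tag{4.4}$$

For a negative fibre, let $J_t$ and $J_*$ be the supports of $y(H_t)-y(C_-)$ and $y(H_*)-y(C_-)$. They satisfy the same relations. On its support, each of these vectors equals $-1$ inside $Y$ and $+1$ outside $Y$.

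Spheres belonging to different singular fibres are orthogonal. Hence the sets of two different fibres of the same sign are disjoint. For a set $I$ of a positive fibre and a set $J$ of a negative one, orthogonality reads
$$|I\cap J\cap Y|=|(I\cap J)\setminus Y| .\tag{4.5}$$

Assign to each singular fibre the unique element of $I_1\cap Y$, or of $J_1\cap Y$. This assignment is injective on the fibres of each sign. By (4.3), at least $n-|Y|=-e_0$ elements of $Y$ are assigned to both a positive and a negative fibre. These give at least $-e_0$ disjoint pairs, and the next lemma completes the proof of Theorem 1.1.

**Lemma 4.1** *If a positive fibre $i$ and a negative fibre $j$ are assigned the same element $z\in Y$, then $r_i^++r_j^-\ge1$.*

*Proof.* We first show that $z$ lies in every $I_t$ and every $J_t$.

By (4.5) there is an element $z'\in(I_1\cap J_1)\setminus Y$. By (4.4), each $I_t$ contains $z$ or $z'$. If it contains $z'$, then (4.5) shows that it meets $J_1\cap Y=\{z\}$. So $z\in I_t$ in either case. Symmetrically, $z\in J_t$.

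Put $a_t=y(H_t)-y(H_{t-1})$ for the fibre $i$, where $H_0=C_+$. Define $b_t$ in the same way for the fibre $j$, where $H_0=C_-$. The two families are mutually orthogonal. Their Gram matrices are tridiagonal, with diagonal entries $d_t$ and off-diagonal entries $-1$. By the previous paragraph, the $z$-th coordinate is $\pm1$ on $a_1$ and $b_1$, and zero on all the other vectors.

Suppose that the fibre $i$ is mixed, and let $w$ be the element of $I_*\cap I_p$. By (4.4), $w$ lies neither in $Y$ nor in any $I_t$ with $t<p$. Since $I_*\cap Y=\emptyset$, Equation (4.5) shows that $I_*$ is disjoint from every $J_t$. Thus, among all the vectors $a_t$ and $b_t$, only $a_p$ has a non-zero $w$-th coordinate, and that coordinate is $1$.

We set this coordinate to zero. This lowers $|a_p|^2$ by one and changes no other inner product. If the fibre $j$ is mixed, we modify the last of the vectors $b_t$ in the same way.

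The two Gram matrices are now the matrices $G_i$ and $G_j$ of Lemma 2.1. The $z$-th unit vector projects to the spans of the two families with squared lengths $(G_i^{-1})_{11}$ and $(G_j^{-1})_{11}$. The spans are orthogonal, so
$$1\ge(G_i^{-1})_{11}+(G_j^{-1})_{11}=(1-r_i^+)+(1-r_j^-).\qquad∎$$

## 5. Weak fillability

When $g=0$ every vertical torus separates, and so has zero area in any weak filling. In this case Theorem 1.2 follows from Theorem 1.1. From now on we assume that $g\ge1$.

### 5.1 The obstruction

Suppose that a region $R$ contains no curve which is non-separating in $B$. Then $R$ is planar and its boundary components $\gamma_1,\dots,\gamma_m$ separate $B$. Let $B_i$ be the component of $B\setminus R$ bounded by $\gamma_i$.

Assume for a contradiction that $\xi_D$ has a weak filling. By Proposition 3.4 we may suppose that $M$ is a circle bundle and that the structure is $\xi_\Gamma$.

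If all vertical tori had zero area, Theorem 1.1 would leave only two regions, of equal genus. Since $\gamma_1$ separates, $\Gamma$ would then be connected and both regions would be discs, contrary to $g\ge1$.

So some vertical torus has non-zero area. The curves in the pieces $B_i$ generate $H_1(B)$, so we may assume that it lies over the interior of $B_1$. If this interior contains no component of $\Gamma$, we insert a full twist along the torus by Lemma 3.3(a). This adds two parallel components to $\Gamma$ and leaves $R$ unchanged. Hence we may assume that the interior of $B_1$ meets $\Gamma$.

Cap off $R$ and the $B_i$ with discs. Over these closed surfaces choose circle bundles $M_R,M_1,\dots,M_m$ whose Euler numbers add up to $e(M)$, all negative except possibly that of $M_1$.

By Subsection 2.1, each of them carries an invariant structure with the multicurve and the signs inherited from $B$. For $M_1$ no condition on the Euler number is needed, because its multicurve is non-empty.

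Replace the transverse fibres over the centres of the discs by linearly foliated boundary tori. Join the two tori associated with $\gamma_i$ by a toric layer in which the contact planes rotate by $\pi$, matching fibres with fibres and meridians with meridians. The result is an invariant structure on $M$ with multicurve $\Gamma$, so it is $\xi_\Gamma$.

Each inserted layer has the form $U_v$, where $v$ is the meridian. The form $\omega$ is exact near it, because its torus separates. Applying Lemma 3.2(b) to all the layers gives a connected weak filling of
$$M_R\sqcup M_1\sqcup\dots\sqcup M_m .$$
But $M_R$ is a lens space or $S^3$, with its standard structure, which is planar. By Etnyre [Et], a connected weak filling with a planar boundary component has connected boundary. This is a contradiction. ∎

### 5.2 The construction

Suppose now that every region contains a curve which is non-separating in $B$. The structure $\xi_D$ is obtained by Legendrian surgery from $\xi_\Gamma$ on any circle bundle with Euler number at most $e_0$. So it suffices to fill $\xi_\Gamma$ for arbitrarily negative Euler numbers.

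**Cutting the base.** In a region $R$, choose a curve $c$ which is non-separating in $B$ and is either boundary-parallel or non-separating in $R$. If $\gamma\subset\partial R$ separates $B$, join it to $c$ by a band. This gives a pair of pants bounded by $\gamma$, by $c$ and by a curve $c'$ homologous to $c$. Repeat with a parallel copy of $c'$ for the next separating component of $\partial R$, and so on.

Doing this in every region, we cut $B$ along curves which are disjoint from $\Gamma$ and non-separating in $B$. The pieces $Q$ are of three kinds:

1. subsurfaces of a region;
2. annular neighbourhoods of the non-separating components of $\Gamma$;
3. unions of two pairs of pants along a separating component of $\Gamma$.

Choose $\beta\in H^1(B;\mathbb R)$ which is non-zero on every cutting curve.

**Filling the pieces.** For a compact surface $\Sigma$ with boundary, Subsection 4.1 gives a Stein domain $\Sigma\times S^1\times[-1,1]$. It fills the invariant structure over the double of $\Sigma$ with multicurve $\partial\Sigma$. If $\beta_\Sigma$ is a closed $1$-form on $\Sigma$, adding a small multiple of $\beta_\Sigma\wedge d\theta$ to the symplectic form gives a weak filling. The areas of its vertical tori are proportional to the periods of $\beta_\Sigma$ on the folded curves.

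Each piece $Q$ embeds in such a double, respecting orientations, multicurves and signs, so that these periods agree with those of $\beta$ on $\partial Q$.

- For the first kind, take $\Sigma$ to be $Q$ with a collar attached, and embed $Q$ in the half of the correct sign.
- For the second kind, take $\Sigma$ to be an annulus.
- For the third kind, take $\Sigma$ to be a one-holed torus, and let $x,x'$ be curves forming a basis of $H_1(\Sigma)$. The two pairs of pants are the complement of an annulus around $x$ in one half, and the complement of an annulus around $x'$ in the other. The periods on $x$ and $x'$ can be chosen independently.

We use the same small multiple for all the pieces.

**Gluing.** Each cutting curve now gives two tori of the same non-zero area. Apply Lemma 3.3(b) to them, matching fibres with fibres. One boundary component of the result is the union of the manifolds $Q\times S^1$ and of toric layers. It is a circle bundle over $B$ with an invariant structure. We cap off all the other components.

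It remains to choose the layers transverse to the fibres, so that the multicurve is exactly $\Gamma$. Such a layer is a connection with curvature of a fixed sign. It exists as soon as the slopes at its two ends are in the correct order.

Composing the identification with Dehn twists along the fibre shifts one of the two slopes by any integer. So all sufficiently large shifts in one direction are allowed. Each further unit adds one unit of curvature, and so lowers the Euler number by one. There is at least one cutting curve, so we obtain $\xi_\Gamma$ with arbitrarily negative Euler number. This completes the proof of Theorem 1.2. ∎

## 6. Negative-twisting structures

*Proof of Theorem 1.3.* Suppose first that $g=0$. Tight structures on lens spaces, $S^3$ and $S^1\times S^2$ are Stein fillable, so let $n\ge3$.

- If $e(M)<0$, the structure is Stein fillable by [CM1, Theorem 1.1].
- If $e(M)>0$, it is weakly fillable by [CM2, Proposition 1.4 and Theorem 1.6]. It is then strongly fillable by Lemma 3.1, since $b_1(M)=0$.
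- If $e(M)=0$ and $M$ is not a torus bundle, it is Stein fillable by [CM2, Theorem 4.1].

On the remaining torus bundles, and on $T^3$, the negative-twisting structures without Giroux torsion are Stein fillable. The others are weakly but not strongly fillable, see [DG, Ga2] and [CM2, Section 4].

Now let $g\ge1$ and $M\ne T^3$, and let $-q$ be the maximal twisting number. If $q=1$ and $e_0<2g-2$, the structure is Stein fillable by [Ms, Theorem D].

Otherwise we use [Ms, Theorems C and E]. After an isotopy, the structure is tangent to the fibres outside tight solid tori $V_j$ around the singular fibres. The boundary slope $p_j/q$ of $V_j$ is reduced, no fraction with smaller denominator lies between $r_j$ and $p_j/q$, and
$$p_j=\lfloor qr_j\rfloor+1,\qquad\sum p_j=-e_0q+n-2+2g .$$
It follows that
$$q\,e(M)=2g-2+\sum\big(1-(p_j-qr_j)\big).$$
Each term of the sum is positive, so $e(M)>0$.

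Let $t_j$ be the smaller Farey parent of $p_j/q$, or $t_j=0$ if $q=1$. Then $t_j\le r_j<p_j/q$. Thus $V_j$ is obtained by Legendrian surgeries from the standard solid torus with meridian $t_j$ and boundary slope $p_j/q$.

With these standard solid tori in place, the structure is tangent to the fibres everywhere, and so is isotopic to a transverse one. It is therefore weakly filled by a resolution of the associated orbifold disc bundle [Ms, Theorem A and its proof].

Vertical tori bound solid tori in this filling, so they have zero area. This remains true after the Legendrian surgeries. Since $e(M)\ne0$, vertical tori generate $H_2(M;\mathbb R)$. So $\omega|_M$ is exact, and Lemma 3.1 gives a strong filling. ∎

## 7. Applications

*Proof of Corollary 1.4.* Necessity follows from Proposition 2.2 and Theorem 1.1, because $r_j^\pm\le r_j$.

Conversely, choose $\Gamma$ with $g+1$ components which splits $B$ into two connected planar surfaces. In each of the given pairs, take all stabilisations positive on one leg and all negative on the other. The pairs are then balanced, and Theorem 1.1 applies.

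The last claim follows from Theorem 1.2. ∎

*Proof of Corollary 1.5.* The denominators $a_j$ of the $r_j$ are pairwise coprime, and $|e(M)|=1/(a_1\cdots a_n)$. Suppose that there is a fillable zero-twisting structure.

If $e_0\ge0$, then $e(M)\ge r_1\ge1/a_1$, which is too large.

If $e_0<0$, Corollary 1.4 gives $-e_0$ disjoint pairs with $r_i+r_j\ge1$. For any one of them we then have $e(M)\ge r_i+r_j-1$. By coprimality this number is non-zero, so it is at least $1/(a_ia_j)$. This is again too large, since $n\ge3$. ∎
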